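\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},topsep=2pt,itemsep=0pt}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{set}[theo]{Setting}

\newcommand{\nib}[1]{\noindent{\bf #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\DD}{\Delta}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}

\title{The Oberwolfach problem for graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every large dense quasirandom regular graph decomposes into any prescribed regular spanning graphs of bounded degree whose degrees have the correct sum, and likewise for digraphs. This proves a conjecture of Glock, Joos, Kim, K\"uhn and Osthus, and extends the theorem of Keevash and Staden on two-factors. The method also handles irregular graphs. For large $n$, we characterise the bounded degree graphs that decompose $K_n$, and show that any graphs of order at most $n$ and maximum degree at most $\DD$ pack into $K_n$ if they have at most $(n-\DD-o(1))n/2$ edges in total, which is optimal up to the $o(1)$ term.
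\end{abstract}

\section{Introduction}

The Oberwolfach problem, posed by Ringel in 1967, concerns an odd number $n$ of people who dine repeatedly at the same round tables, each wishing to have each of the others as a neighbour exactly once. In graph terms, it asks for a decomposition of $K_n$ into copies of a given two-factor. Glock, Joos, Kim, K\"uhn and Osthus \cite{GJKKO} solved it for large $n$, and suggested that degree two plays no special role.

\medskip
\nib{Conjecture (Glock, Joos, Kim, K\"uhn and Osthus).}
For every $\DD$ and all large $n$, the complete graph $K_n$ can be decomposed into any family of regular $n$-vertex graphs whose degrees are at most $\DD$ and sum to $n-1$.
\medskip

Keevash and Staden \cite{KS} proved this for arbitrary families of two-factors, in any dense quasirandom regular graph or digraph, and left the general case open. We prove the conjecture and go beyond it in three ways: (a) the host may be any dense quasirandom regular graph, (b) it may be directed, and (c) we obtain sharp results for graphs that are not regular.

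Call a graph on $n$ vertices \emph{$(\eps,t,p)$-typical}, where $0<p\le1$, if each set $S$ of at most $t$ vertices has $(p^{|S|}\pm\eps)n$ common neighbours. For dense graphs this is the notion used in \cite{KS}, up to the value of $\eps$.

\begin{theo}\label{undir}
For all $\alpha>0$ and $\DD$ there are $t$, $\eps>0$ and $n_0$ with the following property. If $G$ is an $r$-regular $(\eps,t,p)$-typical graph on $n\ge n_0$ vertices with $p\ge\alpha$, then $G$ can be decomposed into any family of regular $n$-vertex graphs whose degrees are at most $\DD$ and sum to $r$.
\end{theo}

A digraph is \emph{$(\eps,t,p)$-typical} if for all disjoint sets $S^+,S^-$ of total size $s\le t$ there are $(p^s\pm\eps)n$ vertices that are outneighbours of all of $S^+$ and inneighbours of all of $S^-$. It is \emph{$r$-regular} if all in- and outdegrees equal $r$. An \emph{oriented graph} is a digraph with no cycle of length two. We must exclude such cycles from the graphs being embedded, as a typical digraph need not contain any.

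\begin{theo}\label{dir}
For all $\alpha>0$ and $\DD$ there are $t$, $\eps>0$ and $n_0$ with the following property. If $G$ is an $r$-regular $(\eps,t,p)$-typical digraph on $n\ge n_0$ vertices with $p\ge\alpha$, then $G$ can be decomposed into any family of regular $n$-vertex oriented graphs whose outdegrees are at most $\DD$ and sum to $r$.
\end{theo}

The main theorem of \cite{KS} is the case $\DD=1$ of Theorem \ref{dir}. Both results follow from a general decomposition theorem (Theorem \ref{general}) that does not assume regularity. We give two further applications of it. The first shows that degrees are the only obstruction to decomposing $K_n$ into copies of one bounded degree graph, whatever its order.

\begin{theo}\label{design}
For every $\DD$ there is $n_0$ such that the following holds for $n\ge n_0$. Let $F$ be a graph with at most $n$ vertices and maximum degree at most $\DD$. Then $K_n$ can be decomposed into copies of $F$ if and only if there is a list of copies of $F$ in $K_n$, not necessarily edge-disjoint, whose degrees sum to $n-1$ at every vertex.
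\end{theo}

For fixed $F$ this condition amounts to the divisibility conditions in Wilson's theorem \cite{W}, and for a two-factor it says that $n$ is odd. The second application has no hypothesis besides the maximum degree and the number of edges.

\begin{theo}\label{pack}
For all $\DD$ and $\eta>0$ there is $n_0$ such that the following holds for $n\ge n_0$. Any family of graphs, each with at most $n$ vertices and maximum degree at most $\DD$, and with at most $(n-\DD-\eta)n/2$ edges in total, can be embedded edge-disjointly in $K_n$.
\end{theo}

This is best possible apart from the term $\eta$. Indeed, if $\DD\mid n$ then any edge-disjoint union of copies of $K_{\DD+1}$ in $K_n$ has maximum degree at most $n-\DD$.

We mention the closest earlier results. Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT} proved that bounded degree graphs can be packed into a dense quasirandom graph if $o(n^2)$ edges may be left uncovered; Allen, B\"ottcher, Hladk\'y and Piguet \cite{ABHP} extended this to degenerate graphs. For $K_n$, Theorem \ref{pack} reduces the slack in \cite{KKOT} to $(\DD-1+o(1))n/2$. Exact results have needed special structure in the graphs being packed. Besides two-factors, they cover clique factors (Ray-Chaudhuri and Wilson \cite{RW}), suitable families of bounded degree trees (Joos, Kim, K\"uhn and Osthus \cite{JKKO}), and families with many non-spanning members that have many leaves (Allen, B\"ottcher, Clemens and Taraz \cite{ABCT}). The strongest earlier result that we know towards the conjecture in higher degrees is due to Ehard and Joos \cite{EJ}. They proved Theorem \ref{undir} when linearly many of the graphs each have linearly many vertices in components of bounded size.

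The proofs in \cite{EJ,GJKKO,KS} finish by applying Keevash's theorem on designs \cite{K2}, so they need graphs that break into bounded pieces, which a cubic expander does not. Our proof uses no design theory. Apart from standard facts on concentration, flows and expanders, its only external ingredient is a theorem of Kahn \cite{Ka} on hypergraph matchings.

\medskip
\nib{Notation.}

We identify a graph with its edge set. Until section \ref{sec:design} we treat two settings together. In the \emph{directed setting}, `graph' means digraph, the edge $uv$ goes from $u$ to $v$, the graphs to be embedded are oriented, and the \emph{degree} $\bd_G(v)\in\Z^2$ lists the outdegree and the indegree. In the undirected setting $\bd_G(v)\in\Z$ is the usual degree, and references to directions should be ignored. Maximum degrees count edges of both directions. Neighbours and distances disregard directions. A \emph{signed set} $S$ is a set of vertices with a direction attached to each, and $N_G(S)$ is the set of vertices joined to every vertex of $S$ in the specified direction.

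All host graphs have the same vertex set $V$ of size $n$, whose elements we call \emph{positions}. A \emph{placement} of an $n$-vertex graph $F$ is a bijection $\phi:V(F)\to V$, and $\phi^{-1}(v)$ is the \emph{occupant} of $v$.

We fix $t=k\DD$, where $k$ is an absolute constant defined in section \ref{sec:net}, and write `$(\eps,p)$-typical' for `$(\eps,t,p)$-typical'. Deleting a graph of maximum degree $\eta n$ from such a graph leaves it $(\eps+t\eta,p)$-typical. Keeping each edge independently with probability $q$ leaves it $(2\eps,pq)$-typical with high probability (whp). Every `whp' statement below follows from a union bound and the Chernoff--Hoeffding bounds for hypergeometric variables and for sums of bounded independent variables.

We write $a\ll b$ if $a$ is sufficiently small in terms of $b$. Constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $\alpha$ and $\DD$. We ignore rounding when it is immaterial.

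\section{Overview of the proof}\label{sec:over}

Suppose first that we wish to decompose a regular graph $G$ into triangle-free $r$-regular graphs $F_w$. If we place these arbitrarily then their sum has the same degrees as $G$, so it differs from $G$ by an integer combination of alternating four-cycles. We therefore look for a device that replaces two edges $uv,u'v'$ by $uv',u'v$ and has no other effect.

Let $S$ and $T$ be disjoint sets of sizes $r-1$ and $r$. Place one graph so that $u$ and $u'$ have neighbourhoods $S\cup\{v\}$ and $T$, and another so that they have neighbourhoods $T$ and $S\cup\{v'\}$. Exchanging the occupants of $u$ and $u'$ in both graphs has exactly the required effect. This device constrains only two vertex neighbourhoods in each graph, so the global structure of the graphs is irrelevant. If the graphs have triangles then we cannot use a neighbourhood twice, and instead we use lines in a grid. In this way we can realise a \emph{switch}, which supplies any chosen perfect matching between two given sets of bounded size.

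We have room for only a small multiple of $n^2$ switches, and must install them before we know the error. In section \ref{sec:net} we use integer flows in expanders to build a network of this size for a sparse reserve graph $X$. The network can produce any subgraph of $X$ with a prescribed degree sequence.

The proof then has four steps. First we use a few of the graphs to realise the network, giving an absorber (section \ref{sec:exact}). Next we pack almost all the other graphs (section \ref{sec:approx}). The error here must be much smaller than the absorber, which need not be quasirandom, so we prove an approximate decomposition result for the union of a typical graph and an arbitrary sparse, almost regular graph. Then we use the remaining graphs to cover what is left outside $X$. Finally, the unused part of $X$ automatically has the prescribed degrees, and so is absorbed. Section \ref{sec:moves} supplies the embedding lemmas, and section \ref{sec:pf} assembles the proof.

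Several of these ideas have precedents. Absorbing every admissible subgraph of a sparse reserve, and replacing repeated edges by gadgets, are features of the refined absorption method of Delcourt and Postle \cite{DP}. The covering step is familiar from iterative absorption \cite{BKLO}, and absorbers for regular leftovers appear in \cite{CGL}. Correcting errors by integer combinations of small signed configurations goes back to \cite{GJ} and is central to \cite{K1}. Embedding all the graphs together, one layer at a time, by hypergraph matchings is the approach of \cite{EJ}. The local moves of section \ref{sec:moves} elaborate the exchange argument of Sauer and Spencer \cite{SS}.

For irregular graphs we must also control the degrees. If two degrees both occur often in many of the graphs, then exchanging vertices lets us adjust degree sums by their difference. The few vertices whose degrees cannot be handled in this way are placed in advance. This leads to the following setting.

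\begin{set}\label{set}
Let $(F_w:w\in W)$ be a family of at most $n/\alpha$ graphs, each with $n$ vertices and maximum degree at most $\DD$. Let $\Pi$ be a set of pairs of their vertex degrees, and let $\Lambda$ be the group generated by the differences $\bd-\bd'$ with $\{\bd,\bd'\}\in\Pi$. We are given a \emph{pinning}, which consists of sets $Z_w\sub V(F_w)$ of \emph{pinned} vertices and injections $\psi_w:Z_w\to V$. We assume that each $F_w$ has a vertex degree $\br_w$ such that all its unpinned vertices have degree congruent to $\br_w$ modulo $\Lambda$.
\end{set}

We use the following terms for a subfamily $W'\sub W$.
\begin{itemize}[topsep=2pt,itemsep=0pt]
\item $W'$ is \emph{$\kappa$-flexible} if for each pair in $\Pi$, at least $\kappa|W'|$ of its graphs have at least $\alpha n$ vertices of each of the two degrees.
\item The pinning is \emph{$\gamma$-sparse} if each $|Z_w|\le\gamma n$ and each position lies in at most $\gamma n$ of the sets $\psi_w(Z_w)$. Edges of $F_w[Z_w]$ are \emph{pinned}, and all other edges are \emph{free}.
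\item A \emph{completion} of $W'$ in a graph $R$ consists of placements $\phi_w$ extending $\psi_w$, for $w\in W'$, that map all the free edges to distinct edges of $R$. Its \emph{degree sum} is the function $\sum_{w\in W'}\bd_{\phi_w(F_w)}$ on $V$.
\item Let $\bc_w(v)$ be the degree of the vertex of $F_w$ pinned at $v$, or $\br_w$ if there is none. A \emph{target} for $W'$ is a function $\bb$ on $V$ such that
\[ \bb(v)\equiv\sum_{w\in W'}\bc_w(v) \pmod\Lambda\ \text{ for all } v, \qquad \sum_{v\in V}\bb(v)=\sum_{w\in W'}\sum_{x\in V(F_w)}\bd_{F_w}(x). \]
It is \emph{$\gamma$-flat} if any two of its values differ by at most $\gamma n$ in each coordinate.
\end{itemize}
The degree sum of any completion is a target. Pinning further vertices does not change the set of targets.

\begin{theo}\label{general}
Let $n^{-1}\ll\eps\ll\alpha,\DD^{-1}$, and let $G$ be $(\eps,p)$-typical with $p\ge\alpha$. In Setting \ref{set}, suppose that $W$ is $\alpha$-flexible, that the pinning is $\eps$-sparse and maps the pinned edges to distinct edges of $G$, and that $\bd_G$ is a target for $W$. Then $G$ can be decomposed into copies of the graphs $F_w$, $w\in W$.
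\end{theo}

Theorems \ref{undir} and \ref{dir} follow by discarding any edgeless graphs, taking $\Pi=\emptyset$ and pinning nothing (with $2\DD$ in place of $\DD$ for digraphs).

\section{Tools}

Expanding the square gives the following second moment bound, in which $\E$ denotes the average over $V$.

\begin{lemma}\label{second}
Let $h_1,\dots,h_m:V\to[0,K]$. Suppose for each $i$ that $\E h_i\ge1-\eps$, and that $\E h_ih_j\le1+\eps$ for all but at most $D$ values of $j$. Then $\E(\sum_ih_i-m)^2\le3\eps m^2+K^2Dm$.
\end{lemma}

We also need a standard counting lemma.

\begin{lemma}\label{count}
Let $n^{-1}\ll\eps\ll\kappa,p,\DD^{-1}$ and let $R$ be $(\eps,p)$-typical. Let $\Gamma$ be an (oriented) graph on $[r]$ with $r\le\DD$, and let $Q_1,\dots,Q_r\sub V$ have size at least $\kappa n$. Then at least $\frac12p^{|\Gamma|}(\kappa n)^r$ embeddings of $\Gamma$ in $R$ map each $i$ into $Q_i$.
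\end{lemma}

\begin{proof}
Apply Lemma \ref{second} to the functions $p^{-1}1_{N^+_R(u)}$ with $u$ in a set $Q$. By Cauchy--Schwarz, for all $Q,Q'\sub V$ there are $p|Q||Q'|\pm\eps^{1/3}n^2$ pairs $(u,v)\in Q\times Q'$ with $uv\in R$. In the sum that counts homomorphisms, we can therefore replace the edge indicators by $p$ one at a time, each time with error at most $\eps^{1/3}n^r$. Only $O(n^{r-1})$ maps are not injective.
\end{proof}

Given non-negative weights on the edges of a hypergraph, the \emph{load} of a vertex, or of a pair of vertices, is the total weight of the edges containing it.

\begin{theo}[Kahn \cite{Ka}]\label{kahn}
For all $h$ and $\theta>0$ there is $\sigma>0$ such that the following holds. Suppose that a weighted hypergraph has edges of size at most $h$, that every vertex has load at most $1$, and that every pair of distinct vertices has load at most $\sigma$. Then it has a matching of size at least $1-\theta$ times the total weight.
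\end{theo}

\section{Local moves}\label{sec:moves}

Our first embedding lemma corrects all edges at a given vertex by moving a bounded number of vertices.

\begin{lemma}\label{move}
Let $n^{-1}\ll\eta\ll\beta,p,\DD^{-1}$, let $R$ be $(\eta,p)$-typical, and let $\phi$ be a placement of a graph $F$ of maximum degree at most $\DD$. Suppose that $V(F)$ is partitioned into a set $Z$ and some \emph{classes}, where each class $P$ satisfies $|P|\ge2\DD|Z|$ and $|N_R(S)\cap\phi(P)|\ge\beta n$ for all signed sets $S$ with $|S|\le\DD$.

Then each $x\notin Z$ lies in a set $M\sub V(F)\sm Z$ of size at most $3\DD+4$ such that, by permuting the positions of the vertices of $M$ within classes, we can map every edge meeting $M$ into $R$.
\end{lemma}

\begin{proof}
Given a placement, let $S_y$ be the signed set of positions of the neighbours of $y$. Say that $y$ \emph{fits} $v$ if $v\in N_R(S_y)$, so that moving $y$ to $v$ would put all its edges in $R$. Each $S_y$ meets at most $\DD^2$ others. Applying Lemma \ref{second} to the functions $p^{-|S_y|}1_{N_R(S_y)}$, we see that every placement has the following property.
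\begin{itemize}[topsep=2pt]
\item[$(*)$] If $Q\sub V(F)$ and $|Q|\ge\beta n$, then all but $\sqrt\eta n$ positions are fitted by at least $p^\DD|Q|/2$ vertices of $Q$.
\end{itemize}
Every class $P$ has size at least $\beta n$. Call $v\in\phi(P)$ \emph{good} if at least $p^\DD|P|/2$ vertices of $P$ fit $v$ under $\phi$. All but $\sqrt\eta n/\beta$ positions outside $\phi(Z)$ are good.

Choose $y$ in the class of $x$, neither equal nor adjacent to $x$, so that $y$ and its neighbours lie outside $Z$ and occupy good positions. This excludes at most $\DD|Z|+(\DD+1)(\sqrt\eta n/\beta+1)$ vertices of the class, so it is possible. Exchange $x$ and $y$. Now $x$ and all neighbours of $y$ occupy good positions.

We treat each $z\in\{x\}\cup N_F(y)$ in turn. Let $P$ be its class and $v$ its position. Let $Q$ be the set of vertices of $P$ whose positions are fitted by $z$, and let $Q'$ be the set of vertices of $P$ that fit $v$. Then $|Q|\ge\beta n$ by hypothesis. Also $|Q'|\ge p^\DD\beta n/3$, as $v$ is good and only $O(1)$ vertices have moved. By $(*)$ there are at least $(p^\DD\beta n)^2/8$ pairs $(a,b)\in Q\times Q'$ such that $a$ fits the position of $b$. For all but $O(n)$ of these, $z,a,b$ are distinct and pairwise non-adjacent, and $a,b\notin\{x,y\}\cup N_F(y)$. Take such a pair, and move $z$ to the position of $a$, move $a$ to the position of $b$, and move $b$ to $v$. This puts all edges at $z,a,b$ in $R$ and moves no other edge.

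Let $M$ consist of $y$ and all these triples. Every edge meeting $M$ meets one of the triples, so it ends in $R$.
\end{proof}

An edge that is mapped into $R$ is still mapped into $R$ after such a move. Repeating the lemma therefore maps every edge not inside $Z$ into $R$, without moving $Z$ or changing any $\phi(P)$. We use this to pack a small family with a prescribed degree sum.

\begin{lemma}\label{complete}
Let $n^{-1}\ll\gamma\ll\lambda\ll p,\alpha,\DD^{-1}$ and let $R$ be $(\lambda,p)$-typical. In Setting \ref{set}, let $W'$ be an $\alpha/2$-flexible subfamily of size $\lambda n$ whose pinning is $\gamma$-sparse. Then every $\gamma$-flat target $\bb$ for $W'$ is the degree sum of a completion of $W'$ in $R$.
\end{lemma}

\begin{proof}
Let $\lambda\ll\beta\ll p,\alpha,\DD^{-1}$. The edges used at any time will form a graph of maximum degree at most $\DD\lambda n$.

For each $w\in W'$ start with $Y_w=Z_w$. While some degree is attained outside $Y_w$, but by fewer than $2\DD|Y_w|+\beta n$ vertices, add these vertices to $Y_w$. There are $O(1)$ degrees, so we finish with $|Y_w|=O(\beta n)$. Partition the other vertices into classes by degree. Each class has size at least $2\DD|Y_w|+\beta n$.

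Extend the maps $\psi_w$ to the sets $Y_w$ greedily, mapping the free edges inside these sets to distinct edges of $R$, and choosing no position more than $\sqrt\beta\lambda n$ times. At each step typicality provides $p^\DD n/2$ candidates. Only $O(\sqrt\beta n)$ of them are occupied, have been chosen too often, or require a used edge.

Now extend these maps to placements $\phi_w$ independently and uniformly at random, and let $\bs=\sum_w\bd_{\phi_w(F_w)}$. Each position lies in $O(\sqrt\beta\lambda n)$ of the sets $\phi_w(Y_w)$. For any other $w$, its expected degree is within $O(\beta)$ of the average degree of $F_w$. Hence whp:
\begin{enumerate}
\item $|N_R(S)\cap\phi_w(P)|\ge p^\DD|P|/2$ for every class $P$ of each $F_w$ and all $|S|\le\DD$;
\item $\bs(v)-\bb(v)=O(\sqrt\beta\lambda n)$ for all $v$;
\item for all $u\ne v$ and $\{\bd,\bd'\}\in\Pi$, there are at least $\alpha^3\lambda n/10$ indices $w$ for which the occupants of $u$ and $v$ have degrees $\bd$ and $\bd'$ respectively and lie in classes of size at least $\alpha n/2$.
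\end{enumerate}
The function $\bb-\bs$ takes values in $\Lambda$ and has sum zero. Expand it in a basis of $\Lambda$, pair positive with negative units in each coordinate, and express the basis in terms of the generators. This writes $\bb-\bs$ as a sum of terms $(\bd'-\bd)(1_u-1_v)$ with $\{\bd,\bd'\}\in\Pi$, where each position appears in $O(\sqrt\beta\lambda n)$ terms. The implicit constant is uniform, as there are $O(1)$ possibilities for $\Pi$.

We realise each term by exchanging the occupants of $u$ and $v$ in some $F_w$ given by (iii). We choose $w$ so that neither occupant has been exchanged before and fewer than $\beta^{1/4}n$ exchanges have been made in $F_w$. This excludes $O(\beta^{1/4}\lambda n)$ indices, so it is possible. The degree sum is now $\bb$. As only classes of size at least $\alpha n/2$ were affected, (i) still holds with $p^\DD|P|/3$.

Finally, for each $w$ in turn, apply Lemma \ref{move} repeatedly in the unused part of $R$, with $Z=Y_w$, with $\eta=O(\lambda)$, and with $p^\DD\beta/4$ in place of $\beta$. This gives a completion without changing the degree sum.
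\end{proof}

\section{Switching networks}\label{sec:net}

A \emph{square} is a tuple $(u,u';v,v')$ of four distinct positions, called its \emph{corners}. Its \emph{positive cells} are the pairs $uv,u'v'$ and its \emph{negative cells} are $uv',u'v$. We identify it with the function equal to $1$ on its positive cells, $-1$ on its negative cells and $0$ elsewhere. Cells need not be edges of any host graph.

\begin{lemma}\label{squares}
There is an absolute integer constant $C$ such that the following holds for $n^{-1}\ll\rho\ll1$. Let $X$ be a graph on $V$ with all (in- and out-) degrees between $2$ and $2\rho n$. Then there is a list of squares such that
\begin{enumerate}
\item each pair is a cell of at most $C$ squares, and each position is a corner of at most $C\rho^{1/3}n$;
\item each edge of $X$ is a negative cell of some square;
\item if $L,L_0\sub X$ and $\bd_L=\bd_{L_0}$ then $1_L-1_{L_0}$ is the sum of a sublist.
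\end{enumerate}
\end{lemma}

\begin{proof}
All implicit constants in this proof are absolute. Every finite set $U$ carries a graph $E_U$ of maximum degree $O(1)$ in which each $S\sub U$ sends at least $\min\{|S|,|U\sm S|\}$ edges to $U\sm S$. Indeed, we can take a complete graph if $U$ is small and a random regular graph otherwise \cite{Bo}. Orient $E_U$ arbitrarily, put $\partial e=1_v-1_{v'}$ for $e=vv'$, and extend $\partial$ linearly. By the integral max-flow min-cut theorem,
\begin{equation}\label{flow}
\text{each } h\in\Z^U \text{ with sum zero equals } \partial y \text{ for some } y\in\Z^{E_U} \text{ with } \|y\|_\infty\le\|h\|_\infty.
\end{equation}

Suppose first that $X$ is directed. We regard functions on $V\times V$ as matrices, so that a square is $(1_u-1_{u'})\otimes(1_v-1_{v'})$. Call a matrix \emph{balanced} if its entries lie in $\{0,\pm1\}$ and its row and column sums vanish. We will choose squares so that every balanced $f$ supported on $X$ is an integer combination of them with coefficients in $[-2,2]$. Fix disjoint sets $V_1,V_2\sub V$ of size $m=\rho^{1/3}n$.

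\emph{Step 1: moving the rows into $V_1$.} For each $u\in V$ and each edge $e=vv'$ of $E_{N^+_X(u)}$, choose $a=a(u,e)\in V_1\sm\{u,v,v'\}$ and take the square $(u,a;v,v')$. We require that the cells $av,av'$ arising from all these choices are distinct, and that no $a$ is chosen more than $\sqrt\rho n$ times. There are $O(\rho n^2)$ choices to make, and $O(\rho n)$ of them involve any given column. Thus only $O(\sqrt\rho n)<m$ elements are ever forbidden, and we can choose greedily. Let $X'\sub V_1\times V$ be the set of these cells $av,av'$.

By \eqref{flow}, row $u$ of $f$ is $\partial y_u$ with $\|y_u\|_\infty\le1$. Put
\[ f'=f-\sum_{u,e}y_u(e)\,(1_u-1_{a(u,e)})\otimes\partial e=\sum_{u,e}y_u(e)\,1_{a(u,e)}\otimes\partial e. \]
By the first expression, the row and column sums of $f'$ vanish. By the second, $f'$ is supported on $X'$ and has entries in $\{0,\pm1\}$.

\emph{Step 2: moving the columns into $V_2$.} The set $X'$ has $O(\rho n^2)$ cells, none on the diagonal, and $O(\sqrt\rho n)$ in each row and column. These bounds suffice to repeat Step 1 for $X'$ and $V_2$, with rows and columns interchanged. This reduces $f'$ to a balanced matrix $f''$ supported on $V_1\times V_2$.

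\emph{Step 3: a product of expanders.} Take the squares $\partial e\otimes\partial e'$ for all $e\in E_{V_1}$ and $e'\in E_{V_2}$. For $v\in V_2$, write column $v$ of $f''$ as $\partial g_v$ with $\|g_v\|_\infty\le1$. The row sums of $f''$ vanish, so $h=\sum_vg_v$ is a circulation, meaning that $\partial h=0$. Also $\|h\|_\infty\le m$.

By the integrality theorem for flows there is an integer circulation $h'$ with $\lfloor h/m\rfloor\le h'\le\lceil h/m\rceil$. It satisfies $\|h'\|_\infty\le1$ and $\|h-h'\|_\infty\le m-1$. By induction we can therefore write $h=\sum_{v\in V_2}h_v$, where each $h_v$ is an integer circulation with $\|h_v\|_\infty\le1$.

Put $g'_v=g_v-h_v$. Then $\partial g'_v$ is still column $v$ of $f''$, and now $\sum_vg'_v=0$. For each $e\in E_{V_1}$ we may thus apply \eqref{flow} to the function $v\mapsto g'_v(e)$, writing it as $\partial y_e$ with $\|y_e\|_\infty\le2$. This gives $f''=\sum_{e,e'}y_e(e')\,\partial e\otimes\partial e'$, as required.

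Our list consists of two copies of each chosen square and two copies of its negative. Property (i) is clear from the construction. Property (ii) holds by Step 1, as the graphs $E_{N^+_X(u)}$ have no isolated vertices. Property (iii) holds as $1_L-1_{L_0}$ is balanced.

If $X$ is undirected, apply the above to the digraph with both orientations of each edge of $X$, and then forget directions. For (iii), partition $L\triangle L_0$ into closed trails that alternate between $L$ and $L_0$. Direct the edges of $L$ forwards along these trails with sign $+1$, and those of $L_0$ backwards with sign $-1$. This gives a balanced matrix, which becomes $1_L-1_{L_0}$ when directions are forgotten.
\end{proof}

Let $k=8C+2$. A \emph{switch} is a pair $(U,U')$ of disjoint $k$-subsets of $V$. A \emph{state} of the switch is any perfect matching directed from $U$ to $U'$. Next we enlarge the squares to switches, so that each cell is simulated by edges of a host graph and no edge is repeated.

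\begin{lemma}\label{network}
Let $n^{-1}\ll\eps\ll\rho\ll\mu$. Let $X$ and $R$ be edge-disjoint graphs that are $(\eps,\rho)$-typical and $(\eps,\mu)$-typical respectively, and let $L_0\sub X$. Then there are a list of switches and a graph $A_0\sub R$ such that
\begin{enumerate}
\item each position lies in $O(\rho^{1/4}n)$ switches and in $O(\rho^{1/4}n)$ edges of $A_0$;
\item for every $L\sub X$ with $\bd_L=\bd_{L_0}$, we can choose one state of each switch so that the chosen states partition $A_0\cup L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the squares given by Lemma \ref{squares}. For each of their cells $e=uv$, let $m_e\le C$ be the number of squares having $e$ as a cell, and let $a_e$ be the number having it as a negative cell. Put $b_e=a_e-1_{L_0}(e)$. Then $0\le b_e\le m_e$ by Lemma \ref{squares}(ii).

We define a gadget for $e$ on $u$, $v$ and two new sets $T_{e,u},T_{e,v}$ of size $2C$. Start with $m_e$ edge-disjoint perfect matchings from $T_{e,u}$ to $T_{e,v}$. From each of the first $b_e$ of them select one edge $yz$, so that the selected edges are vertex-disjoint, and replace it by $uz$ and $yv$. The gadget is thus an edge-disjoint union of $b_e$ \emph{long} perfect matchings from $T_{e,u}\cup\{u\}$ to $T_{e,v}\cup\{v\}$ and $m_e-b_e$ \emph{short} ones from $T_{e,u}$ to $T_{e,v}$.

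Embed the gadgets edge-disjointly in $R$, one new vertex at a time, and let $A_0$ be their union. When embedding the gadget for $e$, avoid the corners of the squares containing $e$, the positions already chosen for any cell of these squares, and all positions that have been chosen $\rho^{1/4}n$ times. There are $O(\rho^{1/3}n^2)$ cells, so this forbids $O(\rho^{1/12}n)$ positions, and the used edges have maximum degree $O(\rho^{1/4}n)$. New vertices have degree at most $C$, so typicality always leaves a choice.

For each square $(u,u';v,v')$ we define a switch $(U,U')$. The set $U$ consists of $u$, $u'$ and the four sets $T_{e,x}$, where $e$ is a cell of the square and $x$ is its end in $\{u,u'\}$. We define $U'$ in the same way from $v,v'$. Then (i) holds.

Given $L$, take a sublist of squares with sum $1_L-1_{L_0}$. Say that a square \emph{uses} its positive cells if it is in the sublist, and its negative cells otherwise. A cell $e$ is then used by exactly $a_e+1_L(e)-1_{L_0}(e)=b_e+1_L(e)$ squares. Distribute the $m_e$ matchings of its gadget, one to each square containing $e$, so that the long ones go to squares that use $e$. If $e\in L$ then one square that uses $e$ receives a short matching, and we give this square the edge $e$ as well. The two cells used by a square cover each of its corners once, so the edges it receives form a state of its switch. These states partition $A_0\cup L$.
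\end{proof}

\section{Approximate decomposition}\label{sec:approx}

In this section we pack most of the graphs into a host of the following form.

\begin{set}\label{host}
Let $G'=H\cup B$ be an edge-disjoint union, where $H$ is $(\eps,p)$-typical with $p\ge\alpha/2$, and all (in- and out-) degrees of $B$ are $(b\pm\eps)n$ for some $b\in[\mu/2,2\mu]$. Let $(F_w:w\in W)$ be a family of at most $n/\alpha$ graphs on $n$ vertices, of maximum degree at most $\DD$, with $\sum_w|F_w|=|G'|\pm\eps n^2$.
\end{set}

First we make the total error small, with no control at individual positions.

\begin{lemma}\label{weak}
Let $n^{-1}\ll\eps\ll\delta\ll\mu\ll\alpha,\DD^{-1}$. In Setting \ref{host} there are placements of the $F_w$ under which all but $\delta n^2$ of their edges are mapped to distinct edges of $G'$.
\end{lemma}

\begin{proof}
We may work in the directed setting: otherwise orient the $F_w$ arbitrarily and $G'$ at random, which harmlessly halves $p$ and $b$. Let $\eps\ll\theta\ll\delta$. In this proof $o(1)$ denotes a quantity that tends to zero with $\eps$ and $n^{-1}$ when the other parameters are fixed. We regard the $F_w$ as vertex-disjoint.

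\emph{Layers and types.} As $\mu\ll\alpha,\DD^{-1}$, we can greedily select $|B|$ edges of the family at pairwise distance at least three. Their tails form layer $1$ and their heads form layer $2$. Partition the other vertices into layers $3,\dots,q$, where $q=\DD^2+3$, so that any two vertices of a layer are at distance at least three. Each vertex has at most one neighbour in each layer.

For $j\ge3$, let $e_j^+$ count the edges from earlier layers to layer $j$, and let $e_j^-$ count the edges from layer $j$ to earlier layers. Put $e_j=e_j^++e_j^-$ and $e=\sum_{j\ge3}e_j=(p+o(1))n^2$. Let
\[ p_j=p\Big((1-\theta)\frac{e_j}{e}+\frac{\theta}{q-2}\Big),\qquad\text{so that}\qquad\frac{e_j}{p_jn^2}\le1+2\theta. \]
Split $H$ at random into $(2\eps,p_j)$-typical graphs $H_j$ for $3\le j\le q$. Put $H_2=B$ and $p_2=b$.

The \emph{type} of a vertex records its layer and, for each later layer, whether it has an outneighbour, an inneighbour or no neighbour there. Choose independent uniformly random \emph{initial} placements. For $x\in V(F_w)$, let $P_x$ be the set of initial positions of the vertices of $F_w$ of the same type as $x$. Call $x$ \emph{rare} if $|P_x|<\theta n$. There are $O(\theta n^2)$ rare vertices. For $x$ in layer $2$, let $u_x$ be the initial position of its neighbour in layer $1$. Whp the following hold, where $x$ and $x'$ denote vertices that are not rare.
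\begin{enumerate}
\item For $j\ge3$, $|S|\le2\DD$ and $x,x'$ in different graphs,
\[ |N_{H_j}(S)\cap P_x|=p_j^{|S|}|P_x|+o(n),\qquad|N_{H_j}(S)\cap P_x\cap P_{x'}|=p_j^{|S|}|P_x||P_{x'}|/n+o(n). \]
\item For $j\ge3$ and $u\in V$, there are $e_j^+/n+o(n)$ graphs in which the initial occupant of $u$ lies in a layer before $j$ and has an outneighbour in layer $j$. The same holds for inneighbours with $e_j^-$.
\item Let $x$ be in layer $2$. Then $|N_B^+(u)\cap P_x|=b|P_x|+o(n)$ for all $u$. For all $v$, there are $b|P_x|+o(n)$ vertices $x'$ of the same graph and type as $x$ with $u_{x'}v\in B$.
\item For $uv\in B$, the sum of $|P_x|^{-1}$ over all $x$ in layer $2$ with $u_x=u$ and $v\in P_x$ is at most $b+o(1)$.
\end{enumerate}
For (iv), note that the graphs make independent contributions of at most $1/\theta n$, and the mean of the sum is at most $|B|/n(n-1)$.

\emph{The rounds.} In round $j$ we \emph{settle} some vertices $x$ of layer $j$ at final positions in $P_x$, distinct within each graph, so that their edges to earlier layers are mapped to distinct edges of $H_j$. In round $1$ we settle all of layer $1$ at its initial positions. Split $W$ into $\sqrt n$ groups of size $O(\sqrt n)$. We maintain the following property.
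\begin{itemize}[topsep=2pt]
\item[$(\dagger)$] After round $j$, for any two positions, each group contains at most $j$ graphs in which these positions hold settled vertices with a common neighbour.
\end{itemize}

Consider round $j\ge2$. Call a vertex $x$ of layer $j$ \emph{ready} if it is not rare and all its neighbours in earlier layers are settled. Let $S_x$ be the signed set of their positions. We form a hypergraph with one hyperedge for each ready $x\in V(F_w)$ and each $v\in P_x\cap N_{H_j}(S_x)$. Its elements are
\begin{itemize}[topsep=2pt,itemsep=0pt]
\item the vertex $x$ and the pair $(w,v)$;
\item the $|S_x|$ edges of $H_j$ that are used if $x$ settles at $v$;
\item a \emph{token} $(\{u,v\},g)$, where $g$ is the group of $w$, for each position $u$ of a settled vertex that shares a neighbour with $x$.
\end{itemize}
A matching in this hypergraph specifies a valid round, and the tokens ensure $(\dagger)$. Give the above hyperedge weight $p_j^{-|S_x|}|P_x|^{-1}$. This is at most $K/n$ for some $K$ that is independent of $\eps$ and $n$.

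A token lies in $O(\sqrt n)$ hyperedges. Two edges of $H_j$ in a common hyperedge meet at the new position $v$, and their other ends hold settled vertices with a common neighbour. By $(\dagger)$, they lie together in $O(\sqrt n)$ hyperedges. Any other two elements that are not tokens lie together in $O(1)$ hyperedges. So all tokens and all pairs of elements have load $o(1)$.

By (i) and (iii), each ready vertex has load $1+o(1)$. If $j=2$ then the other elements have load at most $1+o(1)$ by (iii) and (iv). For $j\ge3$ we claim that the amounts by which loads exceed $1+2\theta$ sum to $o(n^2)$.

First fix $w$ and a type in layer $j$, with position set $P$ and with $m$ ready vertices, where $0<m\le|P|$. For $v\in P$ the load of $(w,v)$ is $|P|^{-1}\sum_xh_x(v)$, where $x$ runs over these vertices and $h_x=p_j^{-|S_x|}1_{N_{H_j}(S_x)}$. The sets $S_x$ are disjoint, so Lemma \ref{second} gives $\E|\sum_xh_x-m|=o(n)$. Thus these elements contribute $o(n)$ to the excess, and there are $O(n)$ choices of $w$ and the type.

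Next fix $u\in V$, and consider the ready vertices $x$ that have an inneighbour settled at $u$. They lie in different graphs. A vertex settled at $u$ has the same type as the initial occupant of $u$, so by (ii) their number $m$ is at most $e_j^+/n+o(n)$. The hyperedges with new position $v$ put load $(p_jn)^{-1}\sum_xh_x(v)$ on an edge $uv\in H_j$, where now
\[ h_x=\frac n{|P_x|}\,p_j^{1-|S_x|}\,1_{P_x\cap N_{H_j}(S_x\sm\{u\})}. \]
By $(\dagger)$, each set $S_x\sm\{u\}$ meets $O(\sqrt n)$ of the others. So (i) and Lemma \ref{second} give $\E|\sum_xh_x-m|=o(n)$. Hence these loads exceed $e_j^+/p_jn^2$ by a total of $o(n)$ for each $u$. The same argument applies, with $e_j^-$, to the hyperedges in which the new position is the tail of the edge. Adding the two bounds proves the claim.

Now divide all weights by $1+2\theta$, and then decrease weights until all loads are at most $1$. The second operation loses total weight $o(n^2)$. By Theorem \ref{kahn} we can settle all but $O(\theta n^2)$ of the ready vertices.

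An unsettled vertex prevents at most one vertex of each later layer from being ready. So after $q$ rounds only $O(\theta n^2)$ vertices are unsettled. We place these arbitrarily on the vacant positions.
\end{proof}

Next we use a reserve graph to repair these placements and to make the error small at every position.

\begin{lemma}\label{approx}
Let $n^{-1}\ll\eps\ll\gamma\ll\rho\ll\mu\ll\alpha,\DD^{-1}$. In Setting \ref{host}, suppose that we have an $\eps$-sparse pinning and an $(\eps,\rho)$-typical graph $X$ that is edge-disjoint from $G'$. Then $W$ has a completion in $G'\cup X$ whose free edges are mapped onto a graph $G_1$ such that $G_1\triangle G'$ has maximum degree at most $\gamma n$.
\end{lemma}

\begin{proof}
Let $\eps\ll\delta\ll\kappa\ll\gamma$. Take placements $\phi_w$ from Lemma \ref{weak}, and bring the pinned vertices to their prescribed positions by transpositions. This moves $O(\eps n^2)$ vertices. Call an edge \emph{sound} if it is not among the $\delta n^2$ exceptions and neither end is pinned or has moved. \emph{Mark} every unpinned end of every other edge. There are $O(\delta n^2)$ marks, and the sound edges cover all but $O(\delta n^2)$ edges of $G'$. At any time, we say that a position is \emph{damaged} in $F_w$ if its occupant, or a neighbour of its occupant, is marked.

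Let $V_0$ be the set of positions that are damaged in more than $\sqrt\delta n$ graphs, or lie in more than $\sqrt\delta n$ edges of $G'$ not covered by sound edges. Then $|V_0|=O(\sqrt\delta n)$. Mark all unpinned occupants of $V_0$, and cease to call their edges sound, so that no sound edge meets $V_0$. A position $u\notin V_0$ becomes newly damaged only in graphs where a sound edge joined it to $V_0$. There are at most $2|V_0|$ such graphs, so $u$ is now damaged in $O(\sqrt\delta n)$ graphs.

We will cover the edges at $V_0$ afresh. Let $\ba_w$ be the degree of a uniformly random vertex of $F_w$. Whp $\sum_w\ba_w=\bd_{G'}(v)+O(\eps n)$ for all $v$, and for all but $O(\kappa n)$ indices $w$ at least $\kappa n$ vertices of $F_w$ have degree $\ba_w$. Discard the exceptional indices and $O(\kappa n)$ more, to obtain $W^*\sub W$ such that for all $v$,
\begin{equation}\label{slack}
\text{each coordinate of }\ \bd_{G'}(v)-\sum_{w\in W^*}\ba_w\ \text{ is at least } 2\kappa n \text{ and is } O(\kappa n).
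\end{equation}

We treat the graphs one at a time, moving only vertices that we mark. There will be $O(\sqrt\delta n^2)$ marks in all, and so we will use $O(\sqrt\delta n^2)$ edges of $X$. Call $u\notin V_0$ \emph{heavy} if it is currently damaged in at least $\delta^{1/4}n$ graphs. There are always $O(\delta^{1/4}n)$ heavy positions. The treatment of $F_w$ has three steps.

\emph{Step 1: protection.} Let $Y$ consist of $Z_w$, the occupants of the heavy positions that are not damaged in $F_w$, and the neighbours of these occupants. No vertex of $Y$ is marked, and we will not mark any. Consequently no position outside $V_0$ is ever damaged in more than $\delta^{1/4}n+1$ graphs. Put $Y'=Y$. This set will grow, but its size remains $O(\delta^{1/4}n)$.

\emph{Step 2: stars at $V_0$.} If $w\in W^*$, do the following for each $v\in V_0\sm\psi_w(Z_w)$. Choose a vertex $y$ of degree $\ba_w$ at distance at least three from $Y'$. Choose distinct positions for its neighbours outside $V_0\cup\phi_w(Y')$ so that, with $y$ at $v$, the edges at $y$ go to unused edges of $G'$ and the edges among its neighbours go to unused edges of $X$. To see that this is possible, note that by \eqref{slack} the first requirement leaves at least $\kappa n$ positions for each of the $r\le\DD$ neighbours. Lemma \ref{count} then gives at least $\frac12\rho^{\DD^2}(\kappa n)^r$ embeddings in $X$, of which only $O(\sqrt\delta n^r)$ contain a used edge.

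Bring $y$ and its neighbours to the chosen positions by transpositions. These do not involve $Y'$: the position $v$ is not occupied by $Y$, as it initially held a marked vertex, and it is not occupied by an earlier star. Mark the displaced vertices and all vertices within distance two of $y$. Add $y$ and its neighbours to $Y'$.

\emph{Step 3: repair.} Let $R$ be the unused part of $X$. We have used $O(\delta^{1/4}n)$ edges of $X$ at each position outside $V_0$. At $v\in V_0$ we have used $O(\kappa n)$, since they are used there only by graphs outside $W^*$ or with a pin at $v$. So $R$ is $(O(\kappa),\rho)$-typical. List the marked vertices outside $Y'$, and apply Lemma \ref{move} to each of them, with $Z=Y'$, a single class and $\beta=\rho^\DD/2$. Then mark the resulting sets $M$.

Step 2 creates $O(|V_0|)$ marks in $F_w$, and Step 3 multiplies the number of its marks by $O(1)$. This justifies our bound on the total number of marks.

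Now consider a free edge of $F_w$. If it has no marked end then it is sound and has not moved. If it has a marked end outside $Y'$ then it lies in $R$. Otherwise it lies within the closed neighbourhood of some $y$ from Step 2, and was embedded there. So we obtain a completion. The degree of $G_1\triangle G'$ is $O(\delta^{1/4}n)$ outside $V_0$, by the bound on damage and the definition of $V_0$. It is $O(\kappa n)$ on $V_0$ by \eqref{slack}.
\end{proof}

\section{Exact decomposition}\label{sec:exact}

We now realise the switching network inside the given graphs, to obtain the absorber that will finish the decomposition.

\begin{lemma}\label{absorb}
Let $n^{-1}\ll\eps\ll\rho\ll\lambda\ll\mu,\alpha,\DD^{-1}$, and let $X,R,L_0$ be as in Lemma \ref{network}. In Setting \ref{set}, let $W_0$ be an $\alpha/2$-flexible subfamily of size $\lambda n$, with an $\eps$-sparse pinning, whose graphs have at least $\alpha^2n/4$ edges on average.

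Then there are $A\sub R$ and an $O(\eps)$-flat target $\bb_0$ for $W_0$ such that, for every $L\sub X$ with $\bd_L=\bd_{L_0}$, some completion of $W_0$ has degree sum $\bb_0$ and maps the free edges onto $A\cup L$.
\end{lemma}

\begin{proof}
The function $\sum_{w\in W_0}\bc_w$ is $O(\eps)$-flat, and its total differs from that required of a target by an element of $\Lambda$. Expand this element in a basis of $\Lambda$ and share each coefficient as evenly as possible among the positions. This gives an $O(\eps)$-flat target $\bb_0$.

By averaging, there is a degree $\bd$ with positive outdegree such that $\Omega(\lambda n)$ graphs of $W_0$ each have $\Omega(n)$ vertices of degree $\bd$. Call these graphs \emph{suitable}. Let $r$ be the number of neighbours of a vertex of degree $\bd$, and let $\ell$ be the least prime exceeding $k$ and $\DD$. Take the switches and the graph $A_0$ from Lemma \ref{network}.

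\emph{Realising one switch.} Consider a switch $(U,U')$, where $U=\{u_1,\dots,u_k\}$ and $U'=\{u'_1,\dots,u'_k\}$. Choose distinct suitable graphs $F_{w_i}$, for $i\in\Z_\ell$, that have no pin in $U\cup U'$. In $F_{w_i}$ choose vertices $x_{ij}$ of degree $\bd$, for $j\in[k]$, at distance at least four from each other and from all pinned vertices. List the neighbours of $x_{ij}$ as $x_{ij}^1,\dots,x_{ij}^r$, with the outneighbours first. We will choose distinct positions $z_{s,c}$ for $(s,c)\in(\Z_\ell\times[r])\sm\{(0,1)\}$, avoiding $U\cup U'$ and the pins of these graphs. Then we pin
\[ x_{ij}\mapsto u_j,\qquad x_{ij}^c\mapsto\begin{cases}u'_j&\text{if }(i+jc,c)=(0,1),\\ z_{i+jc,\,c}&\text{otherwise.}\end{cases} \]
For each $i$ this map is injective, as $\ell$ is a prime exceeding $k$ and $r$. The newly pinned edges are those inside the closed neighbourhoods of the $x_{ij}$. Their images are of three kinds.
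\begin{enumerate}
\item The edges $u_ju'_j$ for $j\in[k]$.
\item One edge between each $u_j$ and each $z_{s,c}$, whose direction depends only on $c$. Indeed, given $j,s,c$ there is exactly one $i$ with $i+jc=s$.
\item Images of edges between two neighbours of some $x_{ij}$. These lie on distinct pairs of positions, since the values of $i+jc$ for two different $c$ determine $i$ and $j$.
\end{enumerate}
The edges of kinds (ii) and (iii) form a simple (oriented) graph $\Gamma$, in which $U\cup U'$ is independent and each $z_{s,c}$ has at most $k\DD=t$ neighbours. We choose the $z_{s,c}$ one at a time so that $\Gamma$ lies in the unused part of $R\sm A_0$.

Now let $\pi$ be a permutation of $[k]$, and suppose that we move $x_{ij}$ to $u_{\pi(j)}$ for all $i$ and $j$. The graph $\Gamma$ is unchanged, while the edges of kind (i) become $u_{\pi(j)}u'_j$. So these edges can be made into any state of the switch. Moreover, no degree changes in any of the placed graphs.

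\emph{Realising all switches.} We do this for each switch in turn. We never choose a graph $F_{w_i}$ or a position $z_{s,c}$ that already has $\rho^{1/5}n$ pins. There are $O(\rho^{1/4}n^2)$ pins in all, so this excludes $O(\rho^{1/20}n)$ graphs and positions. By Lemma \ref{network}(i), the pinning remains $2\rho^{1/5}$-sparse, and so the used edges have maximum degree $O(\rho^{1/5}n)$. The other restrictions above therefore exclude $O(\rho^{1/5}n)$ graphs and positions. There are $\Omega(\lambda n)$ suitable graphs, and typicality gives $\mu^tn/2$ candidates for each $z_{s,c}$, so all the choices can be made.

Apply Lemma \ref{complete} to the enlarged pinning in the unused part of $R$, with $\gamma=2\rho^{1/5}$, to get a completion with degree sum $\bb_0$. Let $A$ be the union of $A_0$, all the graphs $\Gamma$, and the edges used in this application. Given $L$, put the switches in the states provided by Lemma \ref{network}(ii). This can be done for all switches simultaneously, as the vertices $x_{ij}$ are distinct and pairwise non-adjacent. The edges of kind (i) then partition $A_0\cup L$. Thus the edges that were free in the original pinning are mapped bijectively to $A\cup L$.
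\end{proof}

\section{The proof}\label{sec:pf}

We prove the general theorem first, and then deduce the two results on complete graphs.

\subsection{Proof of Theorem \ref{general}}

Choose parameters
\[ n^{-1}\ll\eps\ll\gamma\ll\lambda'\ll\rho\ll\lambda\ll\mu\ll\alpha,\DD^{-1}. \]
We will apply the earlier lemmas with $O(\eps)$ in place of $\eps$. As $\bd_G$ is a target, we have $\sum_w|F_w|=|G|\ge\alpha n^2/3$. Choose disjoint random sets $W_0,W_2\sub W$ of sizes $\lambda n$ and $\lambda'n$, and let $W_1$ be the rest of $W$. Whp each of $W_0$ and $W_2$ is $\alpha/2$-flexible, and its graphs have at least $\alpha^2n/4$ edges on average.

Let $D\sub G$ be the image of the pinned edges, and let $D_0$ be the part coming from $W_0$. These graphs have maximum degree $O(\eps n)$. Split $G\sm D$ at random into graphs $X$, $R$ and $H$ that are typical with error $O(\eps)$ and densities $\rho$, $\mu$ and $p-\rho-\mu$. Obtain $L_0$ from $X$ by deleting each edge independently with probability $\sum_{w\in W_2}|F_w|/|X|$. Whp $\bd_{L_0}$ is $O(\eps)$-flat and $|X\sm L_0|=\sum_{w\in W_2}|F_w|\pm\eps n^2$.

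\emph{The absorber.} Apply Lemma \ref{absorb} to obtain $A\sub R$ and $\bb_0$. Taking $L=L_0$ shows that
\begin{equation}\label{b0}
\bb_0=\bd_A+\bd_{L_0}+\bd_{D_0}.
\end{equation}
So $\bd_A$ is $O(\eps)$-flat, and $A$ has maximum degree at most $\DD\lambda n$. Hence all degrees of $B=R\sm A$ are $(b\pm O(\eps))n$ for some $b\in[\mu/2,2\mu]$.

\emph{The approximate decomposition.} The graph $G'=H\cup B$ has size
\[ |G|-|D|-|A\cup L_0|-|X\sm L_0|=\sum_{w\in W_1}|F_w|+O(\eps n^2). \]
By Lemma \ref{approx}, there is a completion of $W_1$ whose free edges are mapped onto some $G_1\sub G'\cup X$, where $G'\sm G_1$ and $G_1\cap X$ have maximum degree at most $\gamma n$. Its degree sum $\bb_1$ is an $O(\gamma)$-flat target for $W_1$. Therefore $\bb_2=\bd_G-\bb_0-\bb_1$ is an $O(\gamma)$-flat target for $W_2$.

\emph{Covering the rest of $G'$.} For each $uv\in G'\sm G_1$ in turn, choose a graph of $W_2$ that has at least $\alpha^2n/8$ edges, fewer than $\sqrt\gamma n$ pins, and no pin at $u$ or $v$. The first condition holds for $\Omega(\lambda'n)$ graphs and the others exclude $O(\sqrt\gamma n)$, so this is possible. Take an edge of this graph at distance at least two from its pinned vertices, and pin it onto $uv$. The resulting pinning of $W_2$ is $2\sqrt\gamma$-sparse. By Lemma \ref{complete}, it has a completion in $X\sm G_1$ with degree sum $\bb_2$.

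\emph{Absorption.} We have now embedded the graphs of $W_1\cup W_2$ edge-disjointly in $G$. The uncovered edges form $D_0\cup A\cup L$ for some $L\sub X$, and this graph has degrees $\bd_G-\bb_1-\bb_2=\bb_0$. Comparing with \eqref{b0} gives $\bd_L=\bd_{L_0}$. By Lemma \ref{absorb}, the graphs of $W_0$ decompose $D_0\cup A\cup L$. This proves Theorem \ref{general}, and with it Theorems \ref{undir} and \ref{dir}. \qed

\subsection{Proof of Theorem \ref{design}}\label{sec:design}

From now on all graphs are undirected and implicit constants depend only on $\DD$. The degree condition is clearly necessary, so suppose that it holds. Add isolated vertices so that $F$ has $n$ vertices, of which $n_d$ have degree $d$. The list has $m=\binom n2/|F|\ge(n-1)/\DD$ members. If $x_v(d)$ counts those having degree $d$ at $v$, then
\begin{equation}\label{system}
\sum_dx_v(d)=m,\qquad\sum_dd\,x_v(d)=n-1,\qquad\sum_vx_v(d)=mn_d.
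\end{equation}

\emph{Balancing.} Replace $x$ by a non-negative integer solution of \eqref{system} that minimises $\sum_{v,d}x_v(d)^2$. We claim that $x_v(d)=mn_d/n+O(1)$. Given $u$ and $v$, write $z=x_u-x_v$ as $\sum_{i=1}^N(1_{d_i}-1_{d'_i})$ without cancellation. The integers $d_i-d'_i$ sum to zero, so we can order them with all partial sums in $[-\DD,\DD]$. If $N$ is large in terms of $\DD$, then some partial sum is repeated often enough to give $\DD+2$ disjoint blocks with sum zero. Two of these blocks involve the same degree. Let $z'$ be the part of $z$ coming from one of these two. Replacing $x_u,x_v$ by $x_u-z',x_v+z'$ gives another non-negative solution, and reduces the sum of squares by $2z'\cdot(z-z')>0$. So $N=O(1)$, which proves the claim.

\emph{Grouping.} Let $h$ be the number of non-isolated vertices of $F$. If $h>n/4$, let each of the $m$ copies form a group on its own. Otherwise, split them into groups of between $s$ and $2s$ copies, where $s=\lfloor n/4h\rfloor$. For each group $w$, let $F_w$ be the disjoint union of the non-isolated parts of its copies, with isolated vertices added to make $n$ vertices. Then $(n-1)/\DD\le|W|\le8n$. All the $F_w$ share a most frequent degree $r$, which we take to be $0$ in the second case. In both cases $|W|r=mr$.

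The number of vertices of a given degree varies by a factor of at most two between the $F_w$. By the pigeonhole principle, we can choose $\xi\ll\alpha\ll\DD^{-1}$, from a finite list depending only on $\DD$, so that each degree is either \emph{common}, occurring at least $\alpha n$ times in every $F_w$, or \emph{scarce}, occurring at most $\xi n$ times in every $F_w$. Let $\Pi$ consist of all pairs of common degrees, and put $\br_w=r$. Let $Z$ be the set of vertices of $F$ of scarce degree, so that $m|Z|=O(\xi n^2)$. We will pin every copy of $Z$.

\emph{Pinning.} For each scarce $d$ with $n_d>0$, write down a list of positions in which each $v$ appears $x_v(d)$ times consecutively. Cut it into $m$ blocks of length $n_d$. Let $\psi_i$ send the $j$th vertex of degree $d$ in $F$ to the $j$th entry of block $i$. This defines maps $\psi_1,\dots,\psi_m:Z\to V$ such that
\begin{enumerate}
\item each position $v$ receives exactly $x_v(d)$ vertices of each scarce degree $d$;
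\item for each $y\in Z$ and $v\in V$, there are $O(m/n)$ indices $i$ with $\psi_i(y)=v$.
\end{enumerate}
In particular, each position receives $O(\xi n)$ vertices. Both properties are preserved if we exchange $\psi_i(y)$ and $\psi_{i'}(y)$.

Fix $i$ and $y$, choose $i'$ uniformly at random, and put $u=\psi_i(y)$ and $u'=\psi_{i'}(y)$. With probability $1-O(\xi)$, all of the following hold:
\begin{itemize}[topsep=2pt,itemsep=0pt]
\item the group of $i$ has no pin at $u'$;
\item the group of $i'$ has no pin at $u$;
\item for each neighbour $z\in Z$ of $y$, neither $u'\psi_i(z)$ nor $u\psi_{i'}(z)$ is the image of a pinned edge.
\end{itemize}
The first and third statements follow from (ii), as each requires some $\psi_{i'}(y)$ or $\psi_{i'}(z)$ to avoid a fixed set of $O(\xi n)$ positions. The second holds because $O(\xi n)$ groups have a pin at $u$, and each group has $O(m/n)$ members.

While two vertices of one group share a position, we apply such an exchange to one of them, which reduces the number of coincidences. Then, while two pinned edges share an image, we apply such an exchange to an end of one of them. This reduces the number of such pairs of edges and creates no coincidence of vertices. We obtain an $O(\xi)$-sparse pinning in which the pinned edges have distinct images. By (i) and \eqref{system},
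\[ \sum_w\bc_w(v)=|W|r+\sum_{d\text{ scarce}}(d-r)x_v(d)\equiv mr+\sum_d(d-r)x_v(d)=n-1\pmod\Lambda. \]
So Theorem \ref{general} applies to $G=K_n$. \qed

\subsection{Proof of Theorem \ref{pack}}

We may assume that $\eta<1$. Add single edges to the family until it has $\lfloor(n-\DD-\eta)n/2\rfloor$ edges. While two graphs each have at most $n/2$ non-isolated vertices, replace them by their disjoint union. After adding or deleting isolated vertices we have a family $(F_w:w\in W)$ of $n$-vertex graphs with $|W|\le3n$. Let $r_w$ be a most frequent degree of $F_w$, and put $\br_w=r_w$.

Call a pair of degrees \emph{$a$-popular} if at least $an$ of the graphs have at least $an$ vertices of each of the two degrees. Fix $\beta\ll\eta,\DD^{-1}$. By the pigeonhole principle, we can choose $\xi\ll\alpha\ll\beta$, from a finite list depending only on $\beta$ and $\DD$, so that every $\xi$-popular pair is $4\alpha$-popular. Let $\Pi$ be the set of these pairs. Let $Z_w$ be the set of vertices of $F_w$ whose degree $d$ satisfies $d\ne r_w$ and $\{d,r_w\}\notin\Pi$. Then $\sum_w|Z_w|=O(\xi n^2)$. Give each $x\in Z_w$ the \emph{weight} $\bd_{F_w}(x)-r_w$, and give all other vertices weight $0$.

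\emph{Batches.} We form weighted $n$-vertex graphs, called \emph{batches}, as follows. Each $F_w$ with $|Z_w|\ge n/4\DD$ is a batch. For each $r$, group the other indices with $r_w=r$ so that the sizes $|Z_w|$ in each group sum to between $n/4\DD$ and $n/2\DD$, apart from one group that may be smaller. Each group gives a batch, namely the disjoint union of its graphs $F_w[Z_w]$ together with isolated vertices of weight $0$. Finally, we add one edgeless batch with total weight
\[ \sum_w\sum_{x\notin Z_w}(\bd_{F_w}(x)-r_w)\in\Lambda, \]
whose weights take at most two values, consecutive in $\Lambda$. (They are all $0$ if $\Lambda=\{0\}$.)

There are $O(\xi n)$ batches, and in each of them any two weights differ by at most $\DD$. Put $c=1/4\DD^2$, and call a batch \emph{ordinary} if two different weights each occur at least $cn$ times in it. All but at most $\DD+2$ batches are ordinary.

We will place the batches edge-disjointly in $K_n$, one at a time. Let $\ell(v)$ be the total weight placed at $v$ so far, let $\bar\ell$ be its average, and call $\ell(v)-\bar\ell$ the \emph{deviation} of $v$. We maintain an integer \emph{window} $[a,a+\DD]$, initially $[0,\DD]$. Positions $v$ with $\ell(v)$ above or below the window are \emph{upper} or \emph{lower outliers}. We will ensure that at all times
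\begin{equation}\label{inv}
\text{there are at most } \sqrt\beta n \text{ outliers, and all deviations lie in } (-2\DD-2,\ \DD+\eta).
\end{equation}
Whenever there are $O(\sqrt\beta n)$ outliers and all deviations are $O(1)$, the average $\bar\ell$ is within $O(\sqrt\beta)$ of the window. Then upper outliers have positive deviation, lower outliers have negative deviation, and all other deviations are at most $\DD+O(\sqrt\beta)$ in absolute value.

\emph{Placing a batch.} Let $\Gamma$ be the next batch. As in the proof of Lemma \ref{complete}, choose a set $Y$ of $O(\beta n)$ vertices so that each weight occurring outside $Y$ occurs there at least $2\DD|Y|+\beta n$ times. By \eqref{inv} and averaging, $\Omega(\eta n)$ positions are not outliers and have deviation at most $\eta/2$. The used edges have maximum degree $O(\xi n)$, so we can greedily embed $\Gamma[Y]$ on unused edges among these positions. Place the other vertices so that positions with larger $\ell(v)$ receive no larger weight. Then apply Lemma \ref{move} repeatedly, with $Z=Y$, $p=1$ and classes given by the weights, to put all of $\Gamma$ on unused edges. This does not change the weight at any position.

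Let $N$ be the set of positions that were not outliers and are not occupied by $Y$. Let $\omega_-$ and $\omega_+$ be the least and greatest weights placed on $N$. For two positions of $N$, the differences in their old values and in their weights are at most $\DD$ in absolute value and do not have the same sign. So their new values differ by at most $\DD$. These new values also lie in $[a+\omega_-,a+\DD+\omega_+]$. We can therefore choose a new window $[a',a'+\DD]$ containing them with $a+\omega_-\le a'\le a+\omega_+$.

New outliers arise only among the $O(\beta n)$ positions of $Y$, and their deviations lie in $[-2\DD-1,\DD+\eta/2]$. In particular, the remarks following \eqref{inv} still apply. An upper outlier receives a weight in $[\omega_+-\DD,\omega_-]$. By the lower bound, it does not become a lower outlier. As $|N|\ge(1-2\sqrt\beta)n$, the average weight of $\Gamma$ is at least $\omega_--O(\sqrt\beta)$, and at least $\omega_-+c/2$ if $\Gamma$ is ordinary. So the deviation of an upper outlier falls by at least $c/2$ at each ordinary batch, and rises by $O(\sqrt\beta)$ in total over the other batches. The symmetric statements hold for lower outliers. Every outlier therefore returns to the window within $O(1)$ steps, and so there are always $O(\beta n)$ outliers. These bounds maintain \eqref{inv}.

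\emph{Conclusion.} Pin each $Z_w$ as it was placed in its batch, so that each position has $O(\xi n)$ pins. Put $b(v)=\sum_wr_w+\ell(v)$. Then $b(v)\equiv\sum_w\bc_w(v)$ modulo $\Lambda$, and $\sum_vb(v)=2\sum_w|F_w|$. The average of $b$ is at most $n-\DD-\eta$, and is within $2/n$ of this value. So by \eqref{inv}, the integers $n-1-b(v)$ are non-negative and $O(1)$.

Let $W'$ be the set of $w$ with $|Z_w|\le\sqrt\xi n$. There are $O(\sqrt\xi n)$ other graphs, so $W'$ is $\alpha$-flexible. Those with $|Z_w|\ge n/4\DD$ are already embedded. We embed the remaining graphs outside $W'$ one at a time, extending their pinnings on unused edges, by Lemma \ref{move} with $Z=Z_w$ and a single class. Let $G^*$ be the union of the embedded graphs outside $W'$. The used edges, including those pinned for $W'$, have maximum degree $O(\sqrt\xi n)$.

The numbers $n-1-b(v)$ have an even sum, which is at least $\eta n$. Among multigraphs with these degrees (loops allowed), choose $J$ to minimise the number of deletions needed to leave a simple graph with no used edge. This number is zero. Otherwise, take an offending edge $uv$. There is an edge $xy$ of $J$ whose ends are neither equal nor joined to $u$ or $v$, either in $J$ or by used edges. Replacing $uv,xy$ by $ux,vy$ would improve $J$.

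Let $G=K_n\sm(J\cup G^*)$. This graph is $(O(\sqrt\xi),1)$-typical and has $\sum_{w\in W'}|F_w|$ edges. Its degrees are $b(v)-\bd_{G^*}(v)\equiv\sum_{w\in W'}\bc_w(v)$ modulo $\Lambda$. By Theorem \ref{general}, it decomposes into the graphs of $W'$, which completes the packing. \qed

\section{Concluding remarks}

Theorem \ref{design} does not extend to arbitrary families of different graphs. For odd $n$, take a Hamilton cycle with one chord, the disjoint union of an edge and an $(n-2)$-cycle, and $(n-5)/2$ Hamilton cycles. Their degrees can be made to sum to $n-1$ everywhere, but only by placing the chord and the isolated edge on the same pair. So this family does not decompose $K_n$, and some condition on pinned edges is needed in Theorem \ref{general}.

Our proof requires typicality only for sets of size $O(\DD)$, but it does rely on quasirandomness. In particular, it does not settle another conjecture from \cite{GJKKO}, that every large $r$-regular graph with even $r\ge(3/4+o(1))n$ decomposes into copies of any given two-factor. In view of the recent proof of Nash-Williams' conjecture by Delcourt and Postle \cite{DP2}, it would be interesting to construct switching networks under this minimum degree condition.

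\end{document}
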